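# The Erdős–O'Neil numbers and a question of Erdős and Hajnal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tran determined the order of the logarithm of the Erdős–O'Neil number $f_{s+t-2}(n,s,t)$ for $s\le t\le c\log n/\log\log n$. We extend his formula to the range $s\log(2et/s)\le c\log n$, which is optimal up to the constant, and prove new upper and lower bounds beyond that range. As a consequence, the least $m$ for which some $N$-vertex graph has both a clique and an independent set of size $\log N$ in every $m$ vertices lies between $\exp((\log\log N)^{3/2-o(1)})$ and $\exp(O((\log\log N)^2))$. This answers in the negative Erdős's question whether $m=(\log N)^3$ is possible.

## 1. Introduction

Logarithms are natural unless indicated, implicit constants are absolute, and $2\le s\le t\le n$.

Call a graph *$(n,s,t)$-good* if every $n$ of its vertices contain both a clique of size $s$ and an independent set of size $t$. Let $f(n,s,t)$ be the least $N$ such that no $N$-vertex graph is good. For $n\ge s+t-2$ this is the number $f_{s+t-2}(n,s,t)$ of Erdős and O'Neil [5], by [12, Lemma 2.1].

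Erdős and Hajnal asked about the inverse function $m_N(k)$, the least $n$ such that some $N$-vertex graph is $(n,k,k)$-good. Erdős asked in particular whether $m_N(\log N)\le(\log N)^3$; see [1].

### Previous results

Using the containers of Balogh and Samotij [3], Tran [12] proved
$$\log f(n,s,t)=\Theta\Big(\frac nt\log\frac{2et}s\Big)\tag{1}$$
for large $n$ and $t\le\log_2 n/(120\log_2\log_2 n)$. His upper bound holds for all $t\le n/\log_2 n$ [12, Lemma 2.2].

For larger $s$, an argument of Alon and Sudakov [2], recalled in Section 5, gives
$$\log f(n,s,t)=O\Big(\frac{n\log n}{st}+\log n\Big).\tag{2}$$

For $k=\lceil\log_2N\rceil$, the best bounds I know of are
$$\Omega\Big(\frac{(\log N)^3}{\log\log N}\Big)\le m_N(k)\le 2^{2^{(\log\log N)^{1/2+o(1)}}}.\tag{3}$$
The lower bound is due to Alon and Sudakov [2], and the upper bound to Alon, Bucić and Sudakov [1].

### New results

There are absolute constants $c,C>0$ for which the following hold.

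**Theorem 1.** *For large $n$, formula (1) holds whenever $s\log(2et/s)\le c\log n$.*

This allows $s=t=\Omega(\log n)$, and for bounded $s$ it allows $t$ to be a power of $n$. The range is optimal up to the constant: by (2), formula (1) fails if $s\log(2et/s)/\log n\to\infty$ and $t=o(n/\log n)$.

**Theorem 2.** *For large $n$ and every integer $\gamma\ge1$ with $s\ge(\log n)^{C\gamma}$,*
$$\log f(n,s,t)\le\max\big\{n/s^{\gamma},\ (\log n)^{C\gamma^2}\big\}.$$

For $s=t=n^\delta$ with fixed $0<\delta<1/2$, this gives $\log f\le(\log n)^{O(1/\delta^2)}$, whereas (2) gives $n^{1-2\delta+o(1)}$.

**Theorem 3.** *For $k\ge2$ and $N\ge3$, we have $m_N(k)\le(Ck\log N)^{3\lceil\log_2k\rceil}$.*

Theorems 2 and 3 improve both sides of (3).

**Corollary 4.** *For large $N$ and $k=\lceil\log_2N\rceil$,*
$$\exp\Big(\Omega\Big(\frac{(\log\log N)^{3/2}}{\sqrt{\log\log\log N}}\Big)\Big)\le m_N(k)\le\exp\big(O((\log\log N)^2)\big).$$
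*In particular, $m_N(k)$ grows faster than every fixed power of $\log N$.*

*Proof.* The upper bound is Theorem 3. Put $n=m_N(k)\ge k$. Then $N<f(n,k,k)$ and $\log\log n=O(\log\log\log N)$. Take $\gamma=\lfloor c'\sqrt{\log\log N/\log\log\log N}\rfloor$, with $c'>0$ so small that $(\log n)^{C\gamma^2}<\log N\le k$. Theorem 2 gives $n\ge k^\gamma\log N$. ∎

I do not determine the correct exponent between $3/2$ and $2$.

The main tool is a new regularity theorem, proved in Section 2. Sections 3, 4 and 5 prove Theorems 2, 3 and 1, respectively.

We use standard facts about relative entropy $\mathrm{KL}$ and mutual information $I$: the chain rule, convexity, data processing, Pinsker's inequality, and superadditivity of relative entropy with respect to a product measure.

## 2. A regularity theorem

Let $\mu$ be the uniform probability measure on a finite set $V$, and let $W:V^2\to[0,1]$ be symmetric. All measures are nonnegative. For a measure $\nu$ and a function $w$, write $|\nu|$ for the total mass, $\nu w$ for the pointwise product, and $\nu(w)=\sum_x\nu(x)w(x)$. Put
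$$W(\nu)=\sum_{x,y}W(x,y)\nu(x)\nu(y),\qquad W^*(\nu)=\min\{1,W(\nu)\}.$$
If $|\nu|\le2$, then $|W^*(\nu)-W^*(\nu')|\le5\|\nu-\nu'\|_1$ for every measure $\nu'$.

An *ensemble* is a finite family $\alpha=(\alpha_i)$ of measures on $V$. We write $|\alpha|$ and $W(\alpha)$ for the corresponding values of $\sum_i\alpha_i$.

- The ensemble has *cost at most $L$* if $\alpha_i\le e^L|\alpha_i|\mu$ for all $i$.
- A *$K$-refinement* of $\alpha$ is an ensemble $\beta=(\beta_i)$ with $\beta_i\le K\alpha_i$ and $|\beta_i|\le|\alpha_i|$ for all $i$.
- The *flattening* $\beta^\flat$ has members $\beta_i^\flat=(|\beta_i|/|\alpha_i|)\alpha_i$, taken to be zero if $\alpha_i=0$.

**Theorem 5.** *For every integer $K\ge2$ and every $0<\varepsilon<1/2$ there is an ensemble of mass $1$ and cost at most $(2\log K/\varepsilon)^{O(1)}$ such that every $K$-refinement $\beta$ satisfies $|W(\beta)-W(\beta^\flat)|\le\varepsilon$.*

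The point is that the cost is polynomial in $\log K$, rather than in $K$.

Take an integer $A\ge\log(4K^2)$ that exceeds a large absolute constant. It suffices to achieve error $O(1/A)$ at cost $A^{O(1)}$. Set
$$q=A^{10},\qquad h=A^{12},\qquad\eta=A^{-14},\qquad\Lambda=(K+2)^h.$$

### Step 1: a random reweighting that one more factor cannot bias

A *test measure* is a measure $\nu\le\Lambda\mu$ with $|\nu|\le2$. A probability distribution of a function $w\in[0,K+2]^V$ is *balanced* if

- $\mathbb E\,w(x)=1$ for every $x\in V$, and
- $\mathbb E\big|\nu(w)-|\nu|\big|\le\eta$ for every test measure $\nu$.

This is a weighted version of a seeded extractor [10]. The balanced distributions form a convex, weakly compact set $\mathcal B$, which contains the point mass at the constant function $1$.

If $w_1,\dots,w_j$ are independent samples from a balanced distribution and $j\le h$, then
$$\mathbb P\big(|\mu(w_1\cdots w_j)-1|>1/A\big)\le1/A.\tag{4}$$
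To see this, multiply $\mu$ by the factors one at a time, stopping when the mass leaves $[1-1/A,1+1/A]$. Each step starts from a test measure. So the expected sum of the absolute changes in mass is at most $h\eta=A^{-2}$, and Markov's inequality applies.

For $\pi\in\mathcal B$, let $P$ be a product of $J$ independent samples from $\pi$, where $J\sim\mathrm{Bin}(h,1/q)$. Define
$$\Psi_\pi(g)=\mathbb E\,W^*(\mu Pg)\qquad(g\in[0,K+2]^V).$$

**Lemma 6.** *There is a finitely supported $\pi\in\mathcal B$ such that $|\mathbb E_{w\sim\sigma}\Psi_\pi(w)-\Psi_\pi(1)|\le3/A$ for every $\sigma\in\mathcal B$.*

*Proof.* We use Ky Fan's inequality [6]. It states that if $\mathcal X$ is a nonempty compact convex subset of a Hausdorff topological vector space, and $\Phi:\mathcal X^2\to\mathbb R$ is continuous in its first argument and concave in its second, then some $x$ satisfies $\sup_y\Phi(x,y)\le\sup_z\Phi(z,z)$.

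Take $\mathcal X=\mathcal B^2$ and
$$\Phi\big((\pi_+,\pi_-),(\sigma_+,\sigma_-)\big)=\mathbb E_{w\sim\sigma_+}\Psi_\pi(w)-\mathbb E_{w\sim\sigma_-}\Psi_\pi(w),\qquad\pi=\tfrac12(\pi_++\pi_-).$$

Suppose $\sigma_\pm=\pi_\pm$, and condition on $J=j$. Both terms are then expectations of the same $[0,1]$-valued function of how many of the $j+1$ factors are drawn from $\pi_+$. That number is $\mathrm{Bin}(j,\frac12)+1$ in the first term and $\mathrm{Bin}(j,\frac12)$ in the second. These laws have total variation distance $2^{-j}\binom j{\lfloor j/2\rfloor}\le(j+1)^{-1/2}$. Since $\mathbb E(J+1)^{-1}\le q/h=A^{-2}$, we get $\Phi\le1/A$ on the diagonal.

Apply Fan's inequality, and take one of $\sigma_+,\sigma_-$ to be the point mass at $1$. This gives $\pi$ satisfying the required bound with $1/A$.

Finally, replace $w\sim\pi$ by its conditional mean given its cell in a fine grid. The new law has finite support and is balanced by Jensen's inequality. For a fine enough grid, $\Psi_\pi$ changes uniformly by at most $1/A$. ∎

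Fix this $\pi$ and write $\Psi=\Psi_\pi$.

### Step 2: a random label of small entropy

An *extension* is a probability measure $\hat\mu$ on $V\times\Theta$, with $\Theta$ finite, whose $V$-marginal is $\mu$. A measure $\phi$ on $V\times\Theta$ is *feasible* if $\phi\le K\hat\mu$ and its $\Theta$-marginal is at most that of $\hat\mu$.

We evaluate $W$ and $W^*$ on measures on $V\times\Theta$ through their $V$-marginals. We write $\Psi(\phi)=\Psi(g)$ if $\phi$ has $V$-marginal $\mu g$.

**Lemma 7.** *There is an extension whose $\Theta$-marginal has entropy at most $A^{51}$, such that $\Psi(\phi)-\Psi(\phi')=O(1/A)$ for all feasible $\phi,\phi'$ with the same $\Theta$-marginal.*

*Proof.* Put $\phi^\flat(x,\theta)=\phi(V\times\{\theta\})\,\hat\mu(x\mid\theta)$. It suffices to make $|\Psi(\phi)-\Psi(\phi^\flat)|=O(1/A)$ for every feasible $\phi$.

Start from the trivial extension and perform $T=KA^{50}$ stages. At stage $i$, choose a feasible $\phi_i$ maximizing this difference for the current extension. Then append to $\theta$ a bit $\theta_i$, equal to $1$ with conditional probability $\phi_i(x,\theta)/(K\hat\mu(x,\theta))$ given $(x,\theta)$.

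Each bit is $1$ with probability at most $1/K$. So the entropy never exceeds $T\log(eK)/K\le A^{51}$.

Let $\mu g_i$ and $\mu b_i$ be the $V$-marginals of $\phi_i$ and $\phi_i^\flat$. Then $0\le g_i\le K$ and $0\le b_i\le1$. We must show that $\Psi(g_i)-\Psi(b_i)=O(1/A)$ for some $i$.

We first claim that every test measure $\nu$ satisfies
$$\frac1T\sum_i|\nu(g_i-b_i)|\le\eta/100.\tag{5}$$
This is trivial if $|\nu|\le\eta/(100K)$. Otherwise $\nu_0=\nu/|\nu|$ satisfies $\mathrm{KL}(\nu_0\|\mu)=O(A^{13})$.

Generate the bits from $x\sim\nu_0$ instead of $x\sim\mu$. Then $\theta_i=1$ with probability $\nu_0(g_i)/K$. The original conditional probability $\hat\mu(\theta_i=1\mid\theta_1,\dots,\theta_{i-1})$ now has mean $\nu_0(b_i)/K$. Data processing, the chain rule and convexity give
$$\sum_i\mathrm{KL}\big(\mathrm{Ber}(\nu_0(g_i)/K)\,\big\|\,\mathrm{Ber}(\nu_0(b_i)/K)\big)=O(A^{13}).$$
Let $d_i=|\nu_0(g_i-b_i)|$. The inequality $\mathrm{KL}(\mathrm{Ber}(a)\|\mathrm{Ber}(b))\ge(a-b)^2/(2\max\{a,b\})$ shows that $d_i^2/(1+d_i)$ has average $O(A^{-37})$. By convexity, $d_i$ has average $O(A^{-18})$. This proves (5).

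Now let $i$ be uniform on a set of at least $T/2$ stages at which $\Psi(g_i)-\Psi(b_i)$ has the same sign. Put $w_i=1-b_i+g_i$ and $\bar w=\mathbb E_iw_i$. Define
$$w_i'=\begin{cases}w_i/\bar w&\text{where }\bar w\ge1,\\ w_i+1-\bar w&\text{elsewhere.}\end{cases}$$
Pointwise, we have $0\le w_i'\le K+2$, $\mathbb E_iw_i'=1$ and $\mathbb E_i|w_i'-w_i|=|\bar w-1|$. Applying (5) to the restrictions of a test measure $\nu$ to $\{\bar w\ge1\}$ and to $\{\bar w<1\}$ gives
$$\mathbb E_i\|\nu w_i'-\nu w_i\|_1\le\eta/25.\tag{6}$$
By (5) and (6), the law of $w_i'$ is balanced.

Take $\nu=\mu P$, with $P$ independent of $i$. Expanding the quadratic forms gives
$$W(\nu w_i)-W(\nu)-W(\nu g_i)+W(\nu b_i)=2\sum_y\nu(y)(1-b_i(y))\,\nu\big(W(\cdot,y)(g_i-b_i)\big).$$
By (4), except with probability $1/A$, the measure $\nu$ is a test measure of mass at most $1+1/A$. Each $\nu W(\cdot,y)$ is then a test measure too. By (5), (6) and Markov's inequality, with probability $1-O(1/A)$ the following three quantities have absolute value at most $1/A$: the right side above, $\nu(g_i-b_i)$, and $\|\nu w_i'-\nu w_i\|_1$.

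In that event all the measures involved have mass at most $1+O(1/A)$, so replacing $W$ by $W^*$ costs $O(1/A)$. Hence, by Lemma 6,
$$\mathbb E_i[\Psi(g_i)-\Psi(b_i)]=\mathbb E_i\Psi(w_i')-\Psi(1)+O(1/A)=O(1/A).$$
The terms on the left have the same sign, so one of them is $O(1/A)$. ∎

Fix this extension $\hat\mu$.

### Step 3: an ensemble from a random table

Take a table of independent samples $w_{u,j}\sim\pi$, for $u\in[h]$ and $j\in[q]$. For $v\in[q]^h$, let $S_v=(w_{u,v_u})_{u\in[h]}$, and let $P_v$ be the product of these $h$ functions. Define an ensemble $\alpha$, indexed by pairs $(v,\theta)$, by
$$\alpha_{v,\theta}=\tfrac12q^{-h}\,\hat\mu(\cdot,\theta)P_v\quad\text{if }\mu(P_v)\le2,\qquad\alpha_{v,\theta}=0\quad\text{otherwise}.$$
Let $\operatorname{err}(\alpha)$ be the maximum of $|W(\beta)-W(\beta^\flat)|$ over its $K$-refinements.

Two independent uniform vectors share $\mathrm{Bin}(h,1/q)$ table entries, which matches the definition of $\Psi$. We show that a refinement cannot adapt to which entries are shared. The conditioning technique is that of correlation rounding [9, 11].

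**Lemma 8.** $\mathbb E\operatorname{err}(\alpha)=O(1/A)$.

*Proof.* Consider any rule assigning a $K$-refinement $\beta$ to each table. We show that $\mathbb E[W(\beta)-W(\beta^\flat)]=O(1/A)$. Applying this to the maximizing rule and to the minimizing rule proves the lemma.

Randomly permute the rows, and the entries within each row, carrying $\beta$ along. The joint law of the table and $\beta$ is then invariant under these permutations.

Let $\beta_v(x,\theta)=q^h\beta_{v,\theta}(x)$. This is a measure of mass at most $1$ on $V\times\Theta$. Sample $x_v$ from $\beta_v$, placing the missing mass on a symbol $*$. Sample $x_v^\flat$ from $\beta_v^\flat$ in the same way. All samples are independent given the table and $\beta$. Evaluate $W$ on samples through their $V$-coordinates, with value $0$ if either sample is $*$. Put $Y_v=(S_v,x_v,x_v^\flat)$.

Given the table and $\beta$, each of $x_v,x_v^\flat$ has density at most $2K$ with respect to the equal mixture of $\hat\mu P_v/\mu(P_v)$ and the point mass at $*$. (If $\mu(P_v)=0$, both samples are $*$.) This mixture depends only on $S_v$. Therefore, for any functions $O,O'$ of the table and of the samples at other vectors,
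$$I(x_v,x_v^\flat\,;\,O\mid S_v,O')\le\log(4K^2)\le A.\tag{7}$$

**Choosing a conditioning.** Call two vectors *disjoint* if they agree in no row. Write $Y_i,S_i$ for the variables at the constant vector $(i,\dots,i)$. By symmetry, the variables $Y_v$ along any sequence of pairwise disjoint vectors have the joint law of $Y_1,Y_2,\dots$.

Put $a=A^3$ and $m=A^6$. The $S_i$ are independent, so symmetry and (7) give
$$(q-m)\,I(S_q;Y_1,\dots,Y_m)\le I(S_{m+1},\dots,S_q;Y_1,\dots,Y_m)\le mA.$$
Using (7) again, $I(Y_q;Y_1,\dots,Y_m)\le2A$. Split $Y_1,\dots,Y_m$ into $A^3$ consecutive groups of size $a$. The chain rule gives $\tau\le m-a$ such that $Z=(Y_1,\dots,Y_\tau)$ satisfies
$$I(Y_q;Y_{\tau+1},\dots,Y_{\tau+a}\mid Z)\le2A^{-2},\qquad I(S_q;Z)\le2A^{-3}.\tag{8}$$

Write $S=S_q$ and $y=x_{(q,\dots,q)}$. Define a second law $\widetilde{\mathbb P}$ for $(Z,S,y)$ as follows. Sample $Z$ and $S$ independently from their true marginals. Then sample $y$ from its true conditional law, taking $y=*$ if that law is undefined. By (8) and Pinsker's inequality, $\widetilde{\mathbb P}$ is within $O(1/A)$ of the true law in total variation.

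Let $\phi_Z$ be the $\widetilde{\mathbb P}$-law of $y$ given $Z$, restricted to $V\times\Theta$. Each $\beta_v$ is at most $K\hat\mu P_v$ and has $\Theta$-marginal at most that of $\hat\mu P_v$. Since $\mathbb EP_v=1$ pointwise, $\phi_Z$ is feasible. We will prove
$$\mathbb E\,W(\beta)=\mathbb E\,\Psi(\phi_Z)+O(1/A).\tag{9}$$

Fix $0\le j\le A^3$ and disjoint $j$-sets $U_1,\dots,U_a\subseteq[h]$. Let $v^i$ equal $q$ on $U_i$ and $\tau+i$ elsewhere. Write $z_i=x_{v^i}$. Let $B_i$ be the restriction of $S$ to $U_i$, which is also part of $S_{v^i}$.

**Two samples are nearly independent given $Z$ and their shared entries.** The chain rule gives
$$I(z_i;y\mid B_i,Z)\le I(z_i;z_{<i},S\mid B_i,Z)+I(z_i;y\mid z_{<i},S,Z).$$
The last terms sum over $i$ to at most $A$, by (7).

To bound the first term on the right, let $v'$ equal $q-1$ on $U_1\cup\dots\cup U_i$ and $q$ elsewhere. Put $O=(Y_{v^1},\dots,Y_{v^{i-1}},Y_{v'})$. Then $(z_{<i},S)$ is determined by $(O,B_i)$, so the term is at most $I(Y_{v^i};O\mid Z)$. The vectors $v^1,\dots,v^i,v'$, together with those defining $Z$, are pairwise disjoint. So (8) bounds this term by $2A^{-2}$.

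Thus $I(z_i;y\mid B_i,Z)\le3A^{-2}$ on average over $i$. By symmetry within rows, $z_i$ and $y$ have the same conditional law given $B_i=B$ and $Z$. Let $\rho^i_{B,Z}$ be its restriction to $V\times\Theta$, taken to be zero where undefined. Pinsker's inequality gives, on average over $i$,
$$\mathbb E\,W(z_i,y)=\mathbb E\,W(\rho^i_{B_i,Z})+O(1/A).\tag{10}$$

**Identifying the conditional law.** For $x\in V$, the formula $\pi_x(w)=w(x)\pi(w)$ defines a probability distribution. For $\xi=(x,\theta)$ we have
$$\widetilde{\mathbb P}(S,\,y=\xi\mid Z)\le K\hat\mu(\xi)\,\pi_x^{\otimes h}(S).$$
So the $\widetilde{\mathbb P}$-law of $S$ given $y=\xi$ and $Z$ has relative entropy at most $\log(K\hat\mu(\xi)/\phi_Z(\xi))$ with respect to $\pi_x^{\otimes h}$. The sum of these bounds, with weights $\phi_Z(\xi)$, is at most $|\phi_Z|\log(K/|\phi_Z|)\le\log K+1\le A$.

Apply superadditivity to the $a$ blocks, followed by Pinsker's inequality. Writing $P_B$ for the product of the functions in $B$, we get, on average over $i$,
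$$\sum_{B,\,\xi=(x,\theta)}\big|\widetilde{\mathbb P}(B_i=B,\,y=\xi\mid Z)-\pi^{\otimes j}(B)P_B(x)\phi_Z(\xi)\big|=O(\sqrt{A/a})=O(1/A).$$

Now average over $Z$. Replace $\widetilde{\mathbb P}$ by the true law, and then replace the law of $(B_i,Z)$ by the product of its marginals. By (8), each replacement costs $O(1/A)$. Hence, on average over $i$,
$$\mathbb E_Z\,\mathbb E_{B\sim\pi^{\otimes j}}\|\rho^i_{B,Z}-\phi_ZP_B\|_1=O(1/A).$$
Make the second replacement in (10) as well. By symmetry, any $v,v'$ agreeing in exactly $j\le A^3$ rows then satisfy
$$\mathbb E\,W(x_v,x_{v'})=\mathbb E_Z\,\mathbb E_{B\sim\pi^{\otimes j}}W^*(\phi_ZP_B)+O(1/A).$$
For independent uniform $v,v'$, the number of agreements is $\mathrm{Bin}(h,1/q)$. It has mean $A^2$, so it exceeds $A^3$ with probability at most $1/A$. Averaging over $v,v'$ proves (9).

**Conclusion.** The same argument for the samples $x_v^\flat$, with the same $Z$, gives $\mathbb E\,W(\beta^\flat)=\mathbb E\,\Psi(\phi'_Z)+O(1/A)$ with $\phi'_Z$ feasible. Since $\beta_v$ and $\beta^\flat_v$ have the same $\Theta$-marginal, so do $\phi_Z$ and $\phi'_Z$. Lemma 7 finishes the proof. ∎

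### Step 4: proof of Theorem 5

Call $(v,\theta)$ *light* if $\sum_x\hat\mu(x,\theta)P_v(x)<e^{-A^{52}}/A$.

By the entropy bound and Markov's inequality, the labels of probability less than $e^{-A^{52}}$ have total probability at most $1/A$. There are at most $e^{A^{52}}$ other labels. Since $\mathbb EP_v=1$, the light members of $\alpha$ have expected total mass $O(1/A)$. By (4), also $\mathbb E\max\{0,\frac12-|\alpha|\}=O(1/A)$.

So some table has $\operatorname{err}(\alpha)=O(1/A)$ and non-light mass at least $1/4$. Delete the light members and rescale to mass $1$. This multiplies the error by at most $16$. The cost is at most $\log(\Lambda A)+A^{52}=A^{O(1)}$. ∎

## 3. Proof of Theorem 2

In this section $n$ is large, $\ell=\lceil\log n\rceil$, and $W$ is the adjacency matrix of a graph $G$. "Refinement" means $2n$-refinement.

**Lemma 9.** *Let $R_1,R_2\ge2$. There is $L=(\ell R_1R_2)^{O(1)}$ such that every nonempty vertex set $X$ carries an ensemble of mass $1$ and cost at most $L$ satisfying one of the following.*

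*(i) Every refinement with $|\beta|\ge1/R_1$ has $W(\beta)\le|\beta|^2/2$.*

*(ii) Every refinement with $|\beta|\ge1/R_2$ has $W(\beta)\ge|\beta|^2/(4R_1^2)$.*

*Proof.* Take $\alpha$ from Theorem 5, with $V=X$ and $\varepsilon=1/(8R_1^2R_2^2)$. If (ii) fails, some refinement $\beta$ of mass $\rho\ge1/R_2$ has $W(\beta^\flat)\le\rho^2/(4R_1^2)+\varepsilon$.

The ensemble $\beta^\flat/\rho$ has mass $1$ and cost at most $L$. If $\beta'$ is a refinement of it, then $\rho\beta'$ is a refinement of $\alpha$ whose flattening is at most $\beta^\flat$. Hence
$$W(\beta')\le\frac1{4R_1^2}+\frac{2\varepsilon}{\rho^2}\le\frac1{2R_1^2}.$$
So $\beta^\flat/\rho$ satisfies (i). ∎

The next lemma uses the Kleitman–Winston algorithm [8].

**Lemma 10.** *Let $M,R\le n$ and $N_0\ge n^5$ be positive integers, and let $0<\delta\le1/2$. Suppose that:*

- *every $N_0$-subset of $X$ contains an $M$-set with clique number at most $k$;*
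- *$\alpha$ is an ensemble of mass $1$ on $X$ with $\alpha_i(x)\le|\alpha_i|/(2N_0)$ for all $i,x$;*
- *every refinement of $\alpha$ with $|\beta|\ge1/R$ has $W(\beta)\le(1-\delta)|\beta|^2$.*

*Then $X$ contains an $RM$-set with clique number $O(\ell^3k/\delta)$.*

*Proof.* We define a random $M$-set $U$ with clique number at most $k$. Choose an index $i$ with probability $|\alpha_i|$. The measure $\alpha_i/|\alpha_i|$ is a mixture of uniform measures on $2N_0$-sets; choose such a set accordingly. Greedily cover at least half of it by disjoint $M$-sets with clique number at most $k$, and choose $U$ uniformly among them. Then
$$\mathbb P(i\text{ is chosen and }x\in U)\le2M\alpha_i(x).$$

For $Y\subseteq X$, put $p(Y)=\mathbb P(U\cap Y\ne\emptyset)$ and $\psi(Y)=\mathbb E\log(1+|U\cap Y|)$. Thus
$$p(Y)\log2\le\psi(Y)\le p(Y)\log(1+n).$$

When $U\cap Y$ is nonempty, select a uniform vertex from it. Let $\beta_i(x)$ be the probability that $i$ is chosen and $x$ is selected. This defines a refinement of mass $p(Y)$. So if $p(Y)\ge1/R$, we can fix a vertex $x(Y)\in Y$ such that $Y\setminus N(x(Y))$ has $\beta$-mass at least $\delta p(Y)$.

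For $z\ge1$ and $0\le z'\le z$ we have $\log(1+z)-\log(1+z-z')\ge z'/(2z)$. Therefore
$$\psi\big(Y\cap N(x(Y))\big)\le\psi(Y)-\frac{\delta p(Y)}2\le\Big(1-\frac\delta{2\log(1+n)}\Big)\psi(Y).\tag{11}$$

Given a clique $Q\subseteq X$, start with $Y=X$ and $F=\emptyset$. While $p(Y)\ge1/R$, examine $x=x(Y)$:

- if $x\in Q$, add $x$ to $F$ and replace $Y$ by $Y\cap N(x)$;
- otherwise, delete $x$ from $Y$.

By (11), the final *fingerprint* $F$ has size at most some integer $\tau=O(\ell^2/\delta)$. The final $Y$ depends only on $F$, since running the algorithm on $F$ reproduces every step. Call it $Y(F)$. We have $F\subseteq Q\subseteq F\cup Y(F)$ and $p(Y(F))<1/R$.

Take independent copies $U_1,\dots,U_R$ of $U$, each listed in a fixed vertex order. They are pairwise disjoint except with probability at most $R^2M^2/N_0\le1/n$.

There are at most $(n^2+1)^\tau$ ways to choose at most $\tau$ positions in these lists. Fix one choice, and condition on the sets containing those positions. Suppose the vertices in those positions form a fingerprint $F$. The probability that at least $z$ of the other sets meet $Y(F)$ is at most $\binom RzR^{-z}\le1/z!$.

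Take $z=10\tau\ell$. By a union bound, with positive probability the sets are disjoint and every clique in their union meets at most $\tau+z$ of them. Their union is the required set. ∎

*Proof of Theorem 2.* Suppose the bound fails, and let $G$ be a good graph on $N=f(n,s,t)-1$ vertices. Then
$$\log N\ge\tfrac12\max\{n/s^\gamma,(\log n)^{C\gamma^2}\}.$$
The graph $G$ has no clique or independent set of size $n$, so $N<4^n$. Put
$$r_1=\ell^4,\qquad R_1=r_1^{4\gamma},\qquad r_2=r_1R_1^2,\qquad R_2=r_2^{4\gamma}.$$
Let $L=\ell^{O(\gamma^2)}$ be given by Lemma 9, and put $N_d=\lceil\sqrt N\rceil\lceil2e^L\rceil^d$. If $C$ is large enough, then
$$r_2^2<s,\qquad R_1\le R_2\le\sqrt{\log N}\le n,\qquad n^5\le N_0,\qquad N_{2\ell}\le N.$$

Let $M_0=\lfloor\log N/(2\ell)\rfloor$. The Erdős–Szekeres bound gives $R(n,M_0)\le n^{M_0}\le N_0$. So every $N_0$ vertices contain both a clique and an independent set of size $M_0$.

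**Claim.** Let $i,j\ge0$ satisfy $r_1^i,r_2^j<s$. Every set $X$ of at least $N_{i+j}$ vertices contains either

- a set of size $M_0R_1^i$ with clique number at most $r_1^i$, or
- a set of size $M_0R_2^j$ with independence number at most $r_2^j$.

We have just proved this when $i=0$ or $j=0$. Otherwise, use induction on $i+j$ and apply Lemma 9 to $X$. Each normalized member of the resulting ensemble has atoms at most $e^L/|X|\le1/(2N_{i+j-1})$.

In case (i), use the claim for $(i-1,j)$. Either the second alternative already holds in $X$, or every $N_{i+j-1}$-subset of $X$ contains a set of size $M=M_0R_1^{i-1}$ with clique number at most $r_1^{i-1}<s$. Goodness forces $M<n$. Lemma 10, with $R=R_1$ and $\delta=1/2$, then gives the first alternative.

In case (ii), use the claim for $(i,j-1)$ in the same way. Apply Lemma 10 to the complement of $G$, with $R=R_2$ and $\delta=1/(4R_1^2)$. The factor lost is $O(\ell^3R_1^2)\le r_2$. This proves the claim.

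Take $i,j$ maximal with $r_1^i,r_2^j<s$. Then $i,j\le\ell$, and both powers are at least $\sqrt s$. The claim gives a set of size at least
$$M_0s^{2\gamma}\ge ns^\gamma/(8\ell)\ge n$$
that has no $s$-clique or has no independent $s$-set. Since $s\le t$, this contradicts goodness. ∎

## 4. Proof of Theorem 3

Alon, Bucić and Sudakov [1] alternate lexicographic powers with random perturbations. We perturb at every level of a binary tree.

Put $d=\lceil\log_2N\rceil$, $p=1/(4dk^2)$ and $D=32d^2k^3+1$. The vertices are the leaves of the complete binary tree of depth $d$.

Independently mark each pair of distinct nodes on the same level: red with probability $p$, blue with probability $p$, and otherwise not at all. Colour a pair of leaves by the deepest mark on a pair of their ancestors, counting each leaf as its own ancestor. If there is no such mark, colour the pair red.

Let $Q_1,\dots,Q_D$ be nonempty sets of at most $k$ leaves, lying below distinct nodes $a_1,\dots,a_D$ of one level. For $i<j$, consider the event that $a_ia_j$ is marked red and no pair in $Q_i\times Q_j$ has a deeper marked pair of ancestors. This event makes all of $Q_i\times Q_j$ red, and has probability at least $p(1-2pdk^2)=p/2$.

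These events involve disjoint sets of marks, so they are independent. The same holds for blue. There are at most $d\,2^{dkD}$ choices of the level and the sets, and
$$2d\,2^{dkD}\exp\big(-pD(D-1)/4\big)=2d\,2^{dkD}e^{-2dkD}<1.$$
So we can fix a colouring in which every such family has a completely red pair $Q_i,Q_j$ and also a completely blue pair.

Let $M=2(d+1)D$. We show by induction on $i\le\lceil\log_2k\rceil$ that every set $X$ of at least $M^i$ leaves contains a red clique of size $2^i$. The case $i=0$ is trivial.

For $i\ge1$, call a node *heavy* if at least $M^{i-1}$ elements of $X$ lie below it. Assign each element of $X$ to its deepest heavy ancestor. Each heavy node receives fewer than $2M^{i-1}$ elements. So there are at least $(d+1)D$ heavy nodes, and some level contains $D$ of them. By induction, $X$ has a red clique of size $2^{i-1}\le k$ below each of these. Two of the cliques are joined completely in red, which completes the induction.

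The same argument applies to blue. Restricting to any $N$ leaves gives $m_N(k)\le M^{\lceil\log_2k\rceil}$, where $M=O(k^3\log^3N)$. ∎

## 5. Proof of Theorem 1

We use a random graph of the same density as Tran's. We replace containers by a covering with convex sets, an approach used for large deviations in [4].

**Lemma 11.** *There is an absolute $c_0>0$ such that the following holds for large $n$. If $r\ge2$, $0<u<1$ and $D:=\max\{r,\,u^{-r},\,1/(1-u)\}\le n^{c_0}$, then*
$$\mathbb P\big(G(n,u)\text{ is }K_r\text{-free}\big)\le(1-u)^{c_0n^2/r}.$$

*Proof.* Consider symmetric matrices $U\in[0,1]^{n\times n}$ with zero diagonal. Let $\iota(z)=\mathrm{KL}(\mathrm{Ber}(z)\|\mathrm{Ber}(u))$, and put
$$\mathcal I(U)=\sum_{x<y}\iota(U_{xy}),\qquad Z_j(U)=\mathbb E\prod_{a<b\le j}U_{x_ax_b},$$
where the $x_a$ are independent uniform vertices. Let $B=c_1\frac{n^2}r\log\frac1{1-u}$, for a small absolute constant $c_1>0$.

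**If $\mathcal I(U)\le B$, then $Z_{2r}(U)\ge D^{-C_1r}$ for an absolute constant $C_1$.**

Call an entry *bad* if it is less than $u/2$. The ratio $\iota(u/2)/\log\frac1{1-u}$ is positive and continuous on $(0,1)$, with positive limits at both ends. So for small $c_1$, at most a $1/(20r)$ fraction of the entries are bad, including the diagonal.

Let $\lambda$ be the average of $\log(1/U_{xy})$, counting bad entries as zero. We have $\lambda=O(\log D/r)$:

- If $u\le1/2$, then $\lambda\le2\log(1/u)$.
- If $u>1/2$, each entry $z$ that is not bad satisfies $\log(1/z)\le2(1-z)\le2\iota(z)+4(1-u)$. Now use $\mathcal I(U)\le B$ and $1-u\le\log(1/u)$.

Take $4r$ independent uniform vertices. By Markov's inequality, with probability at least $1/2$ they span at most $2r$ bad pairs, and the other pairs have product at least $e^{-32r^2\lambda}$. In that event some $2r$ of them span no bad pair. Thus $2^{4r}Z_{2r}(U)\ge\frac12e^{-32r^2\lambda}$, as required.

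**Such a matrix $U$ is far from every $K_r$-free graph $H$.**

Use the cut norm $\|M\|_\square=n^{-2}\max_{S,T}|\sum_{S\times T}M_{xy}|$. Put
$$\zeta=D^{C_1+3},\qquad\varepsilon=\frac1{2r^2\zeta^2},\qquad\Xi=\sum_{j=0}^{2r}\zeta^jZ_j.$$
Suppose $\|U-H\|_\square\le\varepsilon$, and differentiate along the segment from $H$ to $U$. In each term of $Z_j'$, fix the $j-2$ vertices outside the differentiated pair. What remains is their clique weight times an average of $U-H$ against a product of two $[0,1]$-valued functions. Hence $|Z_j'|\le\binom j2\varepsilon Z_{j-2}$, and so $|\Xi'|\le\Xi$. This gives
$$\zeta^rD^{3r}\le\Xi(U)\le e\,\Xi(H)\le er\zeta^r,$$
a contradiction.

**Covering.** We use the Frieze–Kannan argument [7]. If a matrix has cut norm greater than $\varepsilon/2$, subtracting a suitable $\pm(\varepsilon/2)1_{S\times T}$ lowers its mean square by at least $\varepsilon^2/4$. So every graph is within $\varepsilon/2$ of a sum of at most $4/\varepsilon^2$ such matrices.

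Therefore the $K_r$-free graphs split into $\exp(O(n/\varepsilon^2))$ nonempty classes $\mathcal C$, each inside a cut-norm ball of radius $\varepsilon/2$. Let $U$ be the mean adjacency matrix of $G(n,u)$ conditioned on $\mathcal C$. By convexity, $U$ is within $\varepsilon$ of a $K_r$-free graph, so $\mathcal I(U)>B$. Superadditivity gives $\mathcal I(U)\le-\log\mathbb P(\mathcal C)$, so $\mathbb P(\mathcal C)\le e^{-B}$.

Finally, $B\ge c_1n^2/D^2$ and $1/\varepsilon=D^{O(1)}$. For small $c_0$, the sum over all classes is at most $e^{-B/2}$. ∎

*Proof of Theorem 1.* Let $x=2et/s$ and $p=(\log x)/x<1/2$. Assume $s\log x\le c_0\log n$, where we may take $c_0\le1/2$. Then $t\le x^s\le n^{c_0}$, so Tran's upper bound applies.

For both $(r,u)=(s,p)$ and $(r,u)=(t,1-p)$, the parameter $D$ of Lemma 11 is at most $x^s$. Here we use $(1-p)^{-t}\le e^{2pt}\le x^s$. Also $p\le x^{-1/2}$. So a given $n$-set in $G(N,p)$ lacks an $s$-clique or lacks an independent $t$-set with probability at most
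$$(1-p)^{c_0n^2/s}+p^{c_0n^2/t}\le2\exp\Big(-\frac{c_0n^2\log x}{2et}\Big).$$
Take $N=\lfloor\exp(c_0n\log x/(6t))\rfloor$. A union bound over at most $N^n$ sets shows that a good graph on $N$ vertices exists. ∎

**Proof of (2), after Alon and Sudakov.** We include this because it shows that the range in Theorem 1 is sharp. Let $G$ be good, with $N\ge n^4$ vertices. Every set $X$ with $|X|\ge n$ contains at least $\binom{|X|}t/\binom nt\ge(|X|/n)^t$ independent $t$-sets. So some independent $\lfloor t/2\rfloor$-set has at least $|X|/n^2$ common non-neighbours in $X$.

Iterating, every $N/2$ vertices contain an independent set of size $\Omega(t\log N/\log n)$. Independent sets have size less than $n$, so we can find $s-1$ disjoint ones of this size. Their union is $K_s$-free and hence has fewer than $n$ vertices. This gives (2). ∎
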